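\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\CC}{{\mathcal C}^2}
\newcommand{\ep}{\epsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Generic first order mean field games concentrate on finitely many closed orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for a $\CC$ generic potential and in any dimension, the ergodic system of a monotone first order mean field game has a unique invariant measure, carried by finitely many hyperbolic periodic orbits and equilibria. These orbits are a turnpike for the game in finite horizon. The proof rests on a closing lemma for arbitrary Mather measures, in which several orbits are closed at once and all remain minimizing.
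\end{abstract}

\section*{Introduction}

This paper describes the long run distribution of the players in the first order mean field game system
\be\label{MFG}
\left\{\begin{array}{cl}
(i)& -\partial_t u^T+H(x,Du^T)=V(x)+F(x,m^T(t))\quad {\rm in }\ (0,T)\times \T^d\\[1mm]
(ii)& \partial_t m^T-{\rm div}(m^TD_pH(x,Du^T))=0\quad {\rm in }\ (0,T)\times \T^d\\[1mm]
(iii)& m^T(0)=m_0,\quad u^T(T,\cdot)=u^f
\end{array}\right.
\ee
through the structure of the solutions of its ergodic counterpart
\be\label{erg}
\left\{\begin{array}{cl}
(i)& \bar\lambda+H(x,D\bar u)=V(x)+F(x,\bar m)\quad {\rm in}\ \T^d\\[1mm]
(ii)& -{\rm div}(\bar mD_pH(x,D\bar u))=0\quad {\rm in}\ \T^d,\qquad \bar m\in P(\T^d).
\end{array}\right.
\ee
Such systems go back to Lasry and Lions \cite{LL} and to Huang, Malham\'e and Caines \cite{HMC}. The unknown $u^T$ is the optimal cost of one player and $m^T(t)$ is the distribution of all players at time $t$. The coupling $F$ is nonlocal, smoothing and monotone. The external potential $V$ is written apart from the Hamiltonian because we are going to vary it.

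With a nondegenerate diffusion, the ergodic measure is unique and smooth, and $m^T(t)$ is exponentially close to it away from the ends of the time interval \cite{CLLP,CP}. The first order case was taken up by Cardaliaguet \cite{Ca}, whose paper is our starting point. He solved \eqref{erg} by taking for $\bar m$ a Mather measure of the {\it effective potential} $\bar V=V+F(\cdot,\bar m)$. He proved that $\bar\lambda$ and $\bar V$ are unique under a weak coercivity condition on $F$, and that $u^T(0,\cdot)/T\to\bar\lambda$. The theory has since been extended to the whole space and to state constraints \cite{CCMW1,CCMW2}; see also \cite{IMWX,Ni}. These results leave open what $\bar m$ looks like, and hence where the players are. Mather measures can be as complicated as the invariant measures of an arbitrary smooth flow, so a simple answer can only be expected for typical data.

For $F=0$ this is a classical problem. Ma\~n\'e \cite{Ma1} proved that a generic potential has only one Mather measure, and he conjectured \cite{Ma2} that it is carried by a {\it closed orbit}, that is, a periodic orbit or an equilibrium. Figalli and Rifford \cite{FR} proved density in the ${\mathcal C}^1$ topology, and in the $\CC$ topology under a regularity assumption on subsolutions. Contreras \cite{Co2} closed hyperbolic Ma\~n\'e sets by $\CC$ small potentials; together with \cite{CFR}, this settles the $\CC$ case on surfaces. Bernard and Contreras \cite{BC} showed that, in a generic finite dimensional family, every Lagrangian has finitely many ergodic Mather measures.

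The coupling changes the nature of the question. Monotonicity pushes the players apart, so that {\it the effective potential is not generic}: for open sets of $V$ it has several ergodic Mather measures, and the population is shared between them (Example \ref{ex}). A theorem about generic potentials, even Ma\~n\'e's conjecture, says nothing in this situation. Nor can the ergodic components be closed one after the other. Their supports may meet, and a perturbation which closes one of them makes the others cease to be minimizing.

Our main result (Theorem \ref{th:main}) holds under the assumptions of \cite{Ca}, in any dimension and with no smallness condition on $F$: {\it for an open and dense set of $V\in\CC(\T^d)$, the solutions $\bar m$ of \eqref{erg} are carried by a finite union $\Gamma$ of hyperbolic closed orbits, and for a residual set of $V$ the measure $\bar m$ is also unique.} As a consequence we obtain an estimate on the distribution of the players itself,
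$$
\int_0^T\!\!\int_{\T^d}{\rm dist}(x,\Gamma)^2\,m^T(t,x)\,dx\,dt\le C,
$$
with $C$ independent of $T$, and the generic convergence of the time average of $m^T$. For $F=0$ uniqueness leaves room for one orbit only, and the statement reduces to the $\CC$ form of Ma\~n\'e's conjecture on the torus. Our subject is the coexistence of several orbits. We make no claim about topologies finer than $\CC$.

The key step is Theorem \ref{th:closing}: {\it every} Mather measure is a limit of Mather measures of $\CC$ close potentials which are carried by finitely many closed orbits. We first reduce to finitely many ergodic components, by a category argument in the spirit of \cite{Ma1,BC}. From ergodic optimization \cite{YH,Co1,HLMXZ} and from \cite{Co2} we borrow two ideas: digging a channel along a well chosen closed curve, and cutting a curve at a close return. Those works rely on shadowing, which is not available here. Instead we take the best closed curve of bounded period for each component, and we narrow the channel around all these curves one dyadic scale at a time. If the process never stops, the curves become minimizing together. If it stops, we restore the balance between the components and start again with slightly longer curves. The main point is that each component can stop the process at most once.

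Section 1 contains the assumptions and the facts we need from weak KAM theory. In Section 2 we state the closing lemma and deduce the result on the ergodic system. Section 3 proves the closing lemma, and Section 4 deals with the finite horizon problem. The appendix contains the proof of a stability property of minimizing closed orbits.

\section{Preliminaries}

We write $|x-y|$ for the distance on $\T^d=\R^d/\Z^d$, $d_X$ for the distance to a set $X$, and $\CC$ for $\CC(\T^d)$. The set $P(\T^d)$ of probability measures carries the Monge--Wasserstein distance. Our assumptions are those of \cite{Ca}:
\be\label{hypH}
H\in\CC(\T^d\times\R^d),\qquad \bar C^{-1}I_d\le D^2_{pp}H\le \bar C I_d,
\ee
\be\label{hypF}
m\mapsto F(\cdot,m)\ \mbox{ is Lipschitz from $P(\T^d)$ to $\CC$},
\ee
and, for some $\bar c>0$ and all $m,m'\in P(\T^d)$,
\be\label{hypM}
\int (F(x,m)-F(x,m'))\,d(m-m')\ge\bar c\int (F(x,m)-F(x,m'))^2dx .
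\ee
The measure $m_0$ has a bounded density and $u^f\in\CC$.

Let $L(x,v)=\sup_p\{-p\cdot v-H(x,p)\}$. A probability measure $\tilde m$ on $\T^d\times\R^d$ with a finite first moment is {\it closed} if $\int Df(x)\cdot v\,d\tilde m=0$ for all smooth $f$. A {\it loop} of period $\tau$ is a Lipschitz map $\gamma:\R/\tau\Z\to\T^d$; the period need not be minimal. We denote by $\av{f}{\gamma}$ the time average of $f(\gamma,\dot\gamma)$. For a continuous potential $V$ we set
$$
\lambda(V)=\min_{\tilde m\ {\rm closed}}\int(L+V)\,d\tilde m=\inf_{\gamma\ {\rm loop}}\av{L+V}{\gamma}.
$$
The projections on $\T^d$ of the minimizers are the {\it Mather measures} of $V$. They form a compact convex set $\M(V)$. The map $\M$ has a closed graph for the uniform convergence of potentials, and by definition
\be\label{mono}
\int (V-V')\,d(m-m')\le0\qquad\mbox{for } m\in\M(V),\ m'\in\M(V').
\ee

For $V\in\CC$ the following facts are classical \cite{Mat,Ma1,Fa,FS}. The constant $\lambda(V)$ is the only one for which
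\be\label{cell}
\lambda(V)+H(x,Du)=V(x)
\ee
has a viscosity solution on $\T^d$. Such a solution $u$ is Lipschitz and semiconcave. The {\it Mather set} $\Gamma(V)$ is the closure of the union of the supports of the Mather measures. On this set $Du$ exists and does not depend on $u$, and
\be\label{fathi}
|u(x)-u(z)-Du(z)\cdot(x-z)|\le C|x-z|^2\qquad(z\in\Gamma(V),\ x\in\T^d).
\ee
The vector field $Y=-D_pH(\cdot,Du)$ is Lipschitz on $\Gamma(V)$ and defines a flow there. Its orbits, the {\it Mather orbits}, solve the Euler--Lagrange equation of $L+V$ in the energy level $\{H-V=-\lambda(V)\}$. The Mather measures are exactly the invariant probability measures of this flow, and the minimizing closed measures are their lifts by $x\mapsto(x,Y(x))$. All the constants in these statements are uniform for $V$ in a bounded subset of $\CC$, since they come from second order expansions of the action along orbits of bounded speed.

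For a Lipschitz curve $\gamma$ we define the {\it excess}
$$
e_\gamma=L(\gamma,\dot\gamma)+V(\gamma)-\lambda(V)+\frac{d}{dt}u(\gamma).
$$
It vanishes along Mather orbits, and its integral over a loop is the action of $L+V-\lambda(V)$.

\begin{Lemma}\label{lem:basic}
For $V$ in a bounded subset of $\CC$ there is a constant $C_0$, which bounds $Y$ and its Lipschitz constant, with the following properties.

(i) For any Lipschitz curve $\gamma$ and a.e. $t$, we have $e_\gamma(t)\ge0$ and
$$
|\dot\gamma(t)-Y(z)|\le C_0\big(e_\gamma(t)^{1/2}+|\gamma(t)-z|\big)\qquad\forall z\in\Gamma(V).
$$

(ii) Take one or two arcs of Mather orbits, each of duration at least $1$, in cyclic order. Assume that each ends within distance $h\le1$ of the beginning of the next. By moving their points by at most $h$, one obtains a loop with the same total duration, with speed at most $C_0+1$, and on which the action of $L+V-\lambda(V)$ is at most $C_0h^2$.
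\end{Lemma}

\begin{proof}
Let $\gamma$ and $u\circ\gamma$ be differentiable at $t$, let $x=\gamma(t)$, and let $q$ belong to the superdifferential of $u$ at $x$. Then $(u\circ\gamma)'(t)=q\cdot\dot\gamma(t)$ and $H(x,q)\le V(x)-\lambda(V)$. By \eqref{hypH},
$$
e_\gamma(t)\ge(2\bar C)^{-1}|\dot\gamma(t)+D_pH(x,q)|^2 .
$$
For $|w|=|x-z|$, semiconcavity and \eqref{fathi} give
$$
Du(z)\cdot w-C|w|^2\le u(x+w)-u(x)\le q\cdot w+C|w|^2 .
$$
Hence $|q-Du(z)|\le C|x-z|$, and (i) follows.

For (ii), move the endpoint $z$ of an arc by a vector $w$ with $|w|\le h$, interpolating linearly over the last unit of time. By the Euler--Lagrange equation the action changes by $-Du(z)\cdot w+O(h^2)$. By \eqref{fathi} the final value of $u$ changes by $Du(z)\cdot w+O(h^2)$. So the new arc has total excess $O(h^2)$.
\end{proof}

A periodic orbit is called hyperbolic if it is so within its energy level.

\begin{Definition}
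A potential $V\in\CC$ is {\rm locked} if $\Gamma=\Gamma(V)$ is a finite union of closed orbits and $\lambda(V-c\,d_\Gamma^2)=\lambda(V)$ for some $c>0$.
\end{Definition}

\begin{Lemma}\label{lem:locked}
The locked potentials form an open subset of $\CC$, and the Mather orbits of a locked potential are hyperbolic.
\end{Lemma}

For a single orbit this is essentially due to Contreras and Iturriaga \cite{CI}. A proof is given in the appendix.

We shall use two kinds of perturbations. For a compact set $X$ and $s\le1$, mollifying the indicator of $\{d_X>3s/4\}$ at scale $s/8$ and multiplying by $s^2$ gives a smooth {\it step} $S_{X,s}$ with
$$
0\le S_{X,s}\le s^2,\qquad S_{X,s}=0\ \mbox{ on }\{d_X\le s/2\},\qquad S_{X,s}=s^2\ \mbox{ on }\{d_X\ge s\}.
$$
The gradients of the steps $S_{X,2^{-j}s}$, $j\ge0$, have disjoint supports. Therefore
\be\label{steps}
\Big\|\sum_{j=0}^{J}S_{X,2^{-j}s}\Big\|_{\CC}\le C_1\quad\forall J,\qquad\quad \sum_{j=0}^\infty S_{X,2^{-j}s}\le 6\min(d_X^2,s^2),
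\ee
where $C_1$ depends only on $d$.

Next let $X$ be a finite disjoint union of points and embedded closed $\CC$ curves. Near $X$ the nearest point projection $\pi$ is ${\mathcal C}^1$ and $Dd_X^2(x)=2(x-\pi(x))$. So $d_X^2$ is $\CC$ near $X$, with a Hessian of norm at most $2$ on $X$. Fix a smooth concave function $\Theta$, equal to the identity on $[0,1]$ and constant on $[2,\infty)$, and define the {\it well} $B_{X,s}=s^2\Theta(d_X^2/s^2)$. Enlarging $C_1$, we have for all $s$ small enough (depending on $X$)
\be\label{well}
\|B_{X,s}\|_{\CC}\le C_1,\qquad \min(d_X^2,s^2)\le B_{X,s}\le d_X^2 .
\ee
We write $B_X$ when the value of $s$ does not matter.

\section{The ergodic problem}

We use the notion of solution of \cite{Ca}.

\begin{Definition}
A triple $(\bar\lambda,\bar u,\bar m)$ solves \eqref{erg} if $\bar u$ is a Lipschitz viscosity solution of (i), differentiable $\bar m$-a.e., and (ii) holds in the sense of distributions. We denote by ${\mathcal S}(V)$ the set of the corresponding measures $\bar m$.
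\end{Definition}

It is proved in \cite{Ca} that some $m$ satisfies $m\in\M(V+F(\cdot,m))$, and that every such $m$ belongs to ${\mathcal S}(V)$. Conversely, let $(\bar\lambda,\bar u,\bar m)$ be a solution. The lift of $\bar m$ by $v=-D_pH(x,D\bar u)$ is closed. Mollifying the semiconcave function $\bar u$ shows that $\int D\bar u\cdot v\,d\bar m=0$. So the action of the lift is $\bar\lambda=\lambda(V+F(\cdot,\bar m))$. Thus
\be\label{fixed}
{\mathcal S}(V)=\{m\in P(\T^d):\ m\in\M(V+F(\cdot,m))\}.
\ee
By \eqref{mono}, for $m\in{\mathcal S}(V)$ and $m'\in{\mathcal S}(V')$,
\be\label{mono2}
\int(V-V')\,d(m-m')+\int(F(\cdot,m)-F(\cdot,m'))\,d(m-m')\le0 .
\ee
With \eqref{hypM} we recover the fact, also from \cite{Ca}, that $\bar V=V+F(\cdot,\bar m)$ and $\bar\lamb da=\lambda(\bar V)$ depend only on $V$.

\begin{Theorem}\label{th:main}
Assume \eqref{hypH}, \eqref{hypF} and \eqref{hypM}. The set ${\mathcal G}$ of the potentials $V$ for which $\bar V$ is locked is open and dense in $\CC$. For $V\in{\mathcal G}$, there are finitely many hyperbolic closed orbits of $L+\bar V$ such that every $\bar m\in{\mathcal S}(V)$ is a convex combination of the time averages along these orbits. For $V$ in a residual subset of ${\mathcal G}$, the measure $\bar m$ is unique.
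\end{Theorem}

This is a consequence of the following closing lemma, in which $m$ is not assumed to be ergodic.

\begin{Theorem}\label{th:closing}
Assume \eqref{hypH}. For every $V\in\CC$ and every $m\in\M(V)$, there are locked potentials $V_j$ and measures $m_j\in\M(V_j)$ such that $V_j\to V$ in $\CC$ and $m_j\to m$ in $P(\T^d)$.
\end{Theorem}

We shall use Fort's theorem \cite{Fo} twice: an upper semicontinuous map from a complete metric space to the nonempty compact subsets of a metric space is continuous, for the Hausdorff distance, on a residual set.

\begin{proof}[Proof of Theorem \ref{th:main}]
By \eqref{hypF} and \eqref{fixed}, the map ${\mathcal S}$ has a closed graph. Since $P(\T^d)$ is compact and $\bar V$ is unique, $V\mapsto\bar V$ is continuous in $\CC$. So ${\mathcal G}$ is open by Lemma \ref{lem:locked}, which also gives the description of ${\mathcal S}(V)$.

Let $V\in\CC$ and $\bar m\in{\mathcal S}(V)$. Theorem \ref{th:closing} provides locked potentials $W_j\to\bar V$ and $m_j\in\M(W_j)$ with $m_j\to\bar m$. Then $V_j=W_j-F(\cdot,m_j)$ tends to $V$. Moreover $m_j\in{\mathcal S}(V_j)$, so the effective potential of $V_j$ is $W_j$. Hence ${\mathcal G}$ is dense.

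Finally let $V$ be a continuity point of ${\mathcal S}$, let $m,m'\in{\mathcal S}(V)$ and $\chi\in\CC$. Choose $m_s\in{\mathcal S}(V+s\chi)$ tending to $m$ as $s\to0^+$. By \eqref{mono2}, $\int\chi\,d(m_s-m')\le0$. So $\int\chi\,d(m-m')\le0$ for every $\chi$, and $m=m'$.
\end{proof}

\begin{Remark}{\rm
The density argument does not need monotonicity. For any continuous $F:P(\T^d)\to\CC$, every $\bar m\in{\mathcal S}(V)$ is a limit of measures $m_j\in{\mathcal S}(V_j)$ carried by finitely many hyperbolic closed orbits, with $V_j\to V$ in $\CC$.
}\end{Remark}

\begin{Example}\label{ex}{\rm
Let $H(x,p)=\frac12|p|^2-\omega\cdot p$ and $F(\cdot,m)=\xi\star\xi\star m$, where $\xi$ is smooth and even on $\T^d$ and has no vanishing Fourier coefficient. Our assumptions hold. Since $F$ is injective, $\bar m$ is unique and depends continuously on $V$. For $V=0$ it is the Lebesgue measure, and there is no closed Mather orbit if $\omega$ has an irrational direction. So genericity is needed in Theorem \ref{th:main}.

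If $\omega=0$, then $\M(\bar V)$ consists of all probability measures on the set of minima of $\bar V$. Hence $\bar V$ has several Mather measures for {\it all} $V$ near $0$, and the number of closed orbits tends to infinity as $V\to0$ in ${\mathcal G}$.
}\end{Example}

\section{Closing Mather measures}

This section is devoted to the proof of Theorem \ref{th:closing}. Three lemmas reduce the problem to a convenient potential, and two more describe the returns of Mather orbits.

Fix finitely many functions $\psi=(\psi_1,\dots,\psi_q)$ in $\CC$ and consider the complete metric space
$$
{\mathcal Y}=\Big\{\Big(V,\int\psi\,dm\Big):\ V\in\CC,\ m\in\M(V)\Big\}\subset\CC\times\R^q .
$$
By Fort's theorem, the continuity points of $(V,\sigma)\mapsto\M(V)$ are residual in ${\mathcal Y}$.

\begin{Lemma}\label{lem:simplex}
If $(V,\sigma)$ is a continuity point, then $\M(V)$ is the convex hull of finitely many ergodic measures $\mu_1,\dots,\mu_n$.
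\end{Lemma}

\begin{proof}
Distinct ergodic measures are mutually singular, hence linearly independent. So it is enough to prove that $m\mapsto\int\psi\,dm$ is injective on $\M(V)$. Let $E\subset\R^q$ be spanned by the vectors $\int\psi\,d(m-m')$ with $m,m'\in\M(V)$, and let $\Pi$ be the orthogonal projection onto $E$. Given $\chi\in\CC$ and $s>0$, minimize
$$
\int(L+V+s\chi)\,d\tilde m+\frac12\Big|\Pi\Big(\int\psi\,d\tilde m-\sigma\Big)\Big|^2
$$
over closed measures. The projection $m_s$ of a minimizer belongs to $\M(V_s)$, where
$$
V_s=V+s\chi+a_s\cdot\psi,\qquad a_s=\Pi\Big(\int\psi\,dm_s-\sigma\Big).
$$
Comparison with a Mather measure of moment $\sigma$ gives $|a_s|^2\le4s\|\chi\|_\infty$. So, as $s\to0$, $V_s\to V$ and the limit points $m$ of $m_s$ lie in $\M(V)$. For such $m$, the vector $\int\psi\,dm-\sigma$ lies in $E$ and in the kernel of $\Pi$, hence vanishes. Therefore $(V_s,\int\psi\,dm_s)\to(V,\sigma)$, and $\M(V_s)\to\M(V)$.

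Let $(s_*,a_*)\in\R\times E$ be a limit point of $(s,a_s)/(s+|a_s|)$. Divide \eqref{mono}, written for $V_s$ and $V$, by $s+|a_s|$ and pass to the limit. We obtain
$$
\int(s_*\chi+a_*\cdot\psi)\,d(m-m')\le0\qquad\forall m,m'\in\M(V),
$$
and equality follows by symmetry. If $s_*=0$, then $a_*$ is a unit vector of $E$ orthogonal to $E$, which is absurd. So $\int\chi\,d(m-m')=0$ whenever $\int\psi\,d(m-m')=0$. As $\chi$ is arbitrary, the lemma is proved.
\end{proof}

Let $\delta\in(0,1/2)$. There are disjoint compact sets $A_1,\dots,A_n$ with $\mu_k(A_k)\ge1-\delta$. When $\mu_k$ is carried by a closed orbit, we take this orbit for $A_k$. We say that a smooth partition of unity $\phi=(\phi_1,\dots,\phi_n)$ is {\it $\delta$-adapted} if $\phi_k=1$ near $A_k$ for each $k$. For $b\in\R^n$ we write $|b|=\max_k|b_k|$, so that $\|b\cdot\phi\|_\infty\le|b|$.

\begin{Lemma}\label{lem:tune}
Let ${\mathcal U}\subset{\mathcal Y}$ be an open neighborhood of a continuity point $(V,\sigma)$, and let $\phi$ be $\delta$-adapted. There is $C$ such that, for every $W$ small enough in $\CC$, one can find $b\in\R^n$ with $|b|\le C\|W\|_\infty$ for which $V'=V+W+b\cdot\phi$ is the first component of a point of ${\mathcal U}$, and $\lambda(V')=\lambda(V)$.
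\end{Lemma}

\begin{proof}
Choose $m^*$ in the relative interior of $\M(V)$ with $(V,\int\psi\,dm^*)\in{\mathcal U}$. The concave function
$$
h(b)=\lambda(V+W+b\cdot\phi)-\int b\cdot\phi\,dm^*
$$
is invariant under translation by $(1,\dots,1)$. The matrix $(\int\phi_k\,d\mu_l)$ is diagonally dominant, hence invertible. Since $m^*$ is interior, there is $c>0$ such that, when $\sum b_k=0$,
$$
h(b)\le\lambda(V)+\|W\|_\infty+\min_l\int b\cdot\phi\,d(\mu_l-m^*)\le h(0)+2\|W\|_\infty-c|b| .
$$
So $h$ has a maximum point with $|b|\le C\|W\|_\infty$. Translating it, we may also assume $\lambda(V')=\lambda(V)$. The superdifferential of $h$ at $b$ is $\{\int\phi\,d(m-m^*):m\in\M(V')\}$. Hence some $m\in\M(V')$ satisfies $\int\phi\,dm=\int\phi\,dm^*$. As $W\to0$, the limit points of these measures lie in $\M(V)$, and thus equal $m^*$. So $(V',\int\psi\,dm)\in{\mathcal U}$ for small $W$.
\end{proof}

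\begin{Lemma}\label{lem:good}
The continuity points $(V,\sigma)$ such that all closed Mather orbits of $V$ are hyperbolic are dense in ${\mathcal Y}$.
\end{Lemma}

\begin{proof}
Let ${\mathcal Y}_T$ be the set of points whose potential has a non hyperbolic Mather orbit which is an equilibrium or has period at most $T$. It is closed, because hyperbolic closed orbits persist and are isolated invariant sets in nearby energy levels. By Baire's theorem it is enough to show that ${\mathcal Y}_T$ has empty interior.

Otherwise its interior contains a continuity point $(V,\sigma)$. Let $X$ be the union of the closed Mather orbits of $V$; they are finitely many by Lemma \ref{lem:simplex}. Apply Lemma \ref{lem:tune} to $W=sB_X$. For small $s>0$, the potential $V_s=V+sB_X+b_s\cdot\phi$ has a non hyperbolic closed Mather orbit $\gamma_s$ of period at most $T$. Along a sequence $s\to0$, $\gamma_s$ converges uniformly to one of the orbits $\gamma$ of $X$. Near $\gamma$, the function $b_s\cdot\phi$ is a constant $c_s$. Therefore
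$$
\lambda(V)+s\av{B_X}{\gamma_s}+c_s\le\av{L+V_s}{\gamma_s}\le\av{L+V_s}{\gamma}=\lambda(V)+c_s .
$$
So $\gamma_s$ lies in $X$ and is minimizing for $V$: it is the orbit $\gamma$. But $V+sB_X$ is locked and differs from $V_s$ by a constant near $\gamma$. By Lemma \ref{lem:locked}, $\gamma$ is hyperbolic for $V_s$, a contradiction.
\end{proof}

Since $\psi$ is arbitrary and the sets $\M(V')$ are convex, Theorem \ref{th:closing} is reduced to the following statement.
\begin{quote}
$(*)$ Let $(V,\sigma)$ be as in Lemma \ref{lem:good}. There are locked potentials $V'$, arbitrarily close to $V$, such that $\M(V')$ contains measures arbitrarily close to each of $\mu_1,\dots,\mu_n$.
\end{quote}
We fix such a point and replace $L$ by $L+V-\lambda(V)$. From now on $V=0$ and $\lambda(0)=0$.

\medskip
\noindent{\bf Choice of the constants.} Let $C_0$ be given by Lemma \ref{lem:basic} for the unit ball of $\CC$, and let $\kappa=1/(4n)$. Take $\alpha\in(0,1/10)$, which may be arbitrarily small, and $K\ge3$ such that $(1-\alpha)(1+\kappa/2)\ge1+\kappa/4$ and
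\be\label{constK}
\frac{K+2}{(1-\alpha)K}\left[\Big(1+\frac{2C_0}{K}\Big)\frac{1+n\alpha}{1-2\alpha}+\frac{nC_0}{K^2}\right]\le1+\frac\kappa8 .
\ee
Fix $t_0\in(0,1/2]$ with $e^{C_0t_0}\le1+\alpha$. Set $\delta=10^{-4}\alpha^4$ and fix a $\delta$-adapted partition $\phi$.

Next we choose $\ep_1\in(0,1]$. Suppose that $\mu_k$ is carried by a closed orbit. This orbit is hyperbolic, so it has a neighborhood ${\mathcal N}_k$ in phase space, whose closure projects into the interior of $\{\phi_k=1\}$, with the following properties for $\|U\|_{\CC}\le\ep_1$. The orbit has a continuation $\Lambda_U$ for $L+U$, taken in the level $\{H=U\}$ if it is periodic, at distance at least $1/C$ from the boundary of ${\mathcal N}_k$. If $\zeta:[t_1,t_2]\to{\mathcal N}_k$ is an orbit of $L+U$ in this level and $\varrho(t)={\rm dist}(\zeta(t),\Lambda_U)$, then
\be\label{hyp1}
\varrho(t)\le Ce^{-(t-t_1)/C}\varrho(t_1)+Ce^{-(t_2-t)/C}\varrho(t_2),
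\ee
\be\label{hyp2}
\varrho(t_1)\le C|\zeta(t_2)-\zeta(t_1)|\qquad\mbox{if }t_2-t_1\ge t_0 .
\ee
These are the standard estimates near a hyperbolic fixed point of the flow or of the Poincar\'e map; the second is the Anosov closing lemma (see \cite[Chapter 6]{KH}). They are uniform in $U$ because the Hamiltonian vector fields are ${\mathcal C}^1$ close.

We say that $U$ is {\it balanced} if $\|U\|_{\CC}\le\ep_1$, $\lambda(U)=0$, and for each $k$ there is $\nu_k\in\M(U)$ with $\int\phi_k\,d\nu_k\ge1-2\delta$. The potential $0$ is balanced. By Lemma \ref{lem:tune} and the continuity of $\M$ at $(0,\sigma)$, every small enough $\ep\in(0,1)$ has the property
\be\label{balance}
\|W\|_{\CC}\le(n+2)C_1\ep\quad\Longrightarrow\quad W+b\cdot\phi\ \mbox{ is balanced for some }b\in\R^n .
\ee
We fix such an $\ep$ and set
$$
\eta=\frac{\delta^2\ep}{128},\qquad R=1+\frac{C_0(K+2)^2}{\eta}.
$$
It remains to choose a small radius $\rho_0$ and then a large time $N$.

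A loop $\gamma$ is {\it of type $k$} if its speed is at most $C_0+1$ and $\av{\phi_k}{\gamma}\ge1-\alpha$. For such a loop
\be\label{type}
|\av{b\cdot\phi}{\gamma}-b_k|\le2\alpha|b|\qquad\forall b\in\R^n .
\ee
We define
$$
\beta_k(U,N)=\min\{\av{L+U}{\gamma}:\ \gamma\mbox{ of type $k$ and of period at most $N$}\}.
$$
Closing long arcs of a $\mu_k$-generic orbit which nearly return to their starting point shows that $\beta_k(0,N)\to0$ as $N\to\infty$. The minimum is attained: by repeating loops we may assume that their periods lie in $[N/2,N]$, and then use Ascoli's theorem and the lower semicontinuity of the action.

For $z\in\Gamma(U)$, let $y_z$ be the Mather orbit starting from $z$, and let
$$
\Delta(z)=\min_{t_0\le\tau\le R}|y_z(\tau)-z| .
$$

\begin{Lemma}[Short returns]\label{lem:short}
If $\rho_0$ is small enough and $N$ is large enough, the following holds for every $r\in(0,\rho_0]$, every balanced $U$ with $\|U\|_\infty\le4\rho_0^2$, and every $k$: either $\beta_k(U,N)\le\eta r^2$, or $\nu_k(\Delta<K^2r)\le4\delta$.
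\end{Lemma}

\begin{proof}
We argue along a sequence for which $r\to0$ and $\|U\|_\infty\to0$. Since $U$ is bounded in $\CC$, it tends to $0$ in ${\mathcal C}^1$, and the flows converge locally uniformly to the flow of $L$. Up to a subsequence, the lift of $\nu_k$ converges to the lift of a measure $\sum_l\theta_l\mu_l$. As $\int\phi_k\,d\mu_l\le\delta$ for $l\ne k$, we have $\theta_k\ge1-3\delta$.

If $\mu_k$ is not carried by a closed orbit, then by ergodicity $\Delta>0$ $\mu_k$-a.e. for the limit flow. Hence $\limsup\nu_k(\Delta<K^2r)\le3\delta$.

Now let $\mu_k$ be carried by a closed orbit, and let $\eta'>0$ be a small constant. Suppose that some Mather orbit of $U$ comes within $\eta'r$ of $\Lambda_U$ in phase space. Then it returns within $C\eta'r$ of its position after a bounded time, which we may take at least $1$. Lemma \ref{lem:basic}(ii) gives a loop of type $k$, of bounded period, and of mean action at most $C\eta'^2r^2\le\eta r^2$. This is the first alternative.

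Otherwise $\varrho\ge\eta'r$ along all Mather orbits. Let ${\mathcal N}$ be a neighborhood of the unperturbed orbit whose points stay in ${\mathcal N}_k$ during $[0,R]$, for all $U$ far enough in the sequence. In the limit, the lift of $\nu_k$ gives mass at least $1-3\delta$ to ${\mathcal N}$. By \eqref{hyp2} and the Lipschitz continuity of $Y$, the lifted Mather points in ${\mathcal N}$ with $\Delta<K^2r$ satisfy $\varrho\le CK^2r$.

Consider two times at which $\varrho\le CK^2r$ during the same stay in ${\mathcal N}_k$. Applying \eqref{hyp1} at their midpoint, where $\varrho\ge\eta'r$, shows that they differ by at most a constant independent of $r$. On the other hand, a stay which contains such a time lasts at least $c\log(1/r)$, by Gronwall's lemma. By the ergodic theorem, $\nu_k(\varrho\le CK^2r)\le C/\log(1/r)$. So again $\limsup\nu_k(\Delta<K^2r)\le3\delta$.
\end{proof}

The next lemma is a pigeonhole principle. What matters is that the length of $J$ exceeds the bound $N'$ on the periods by a small fraction only.

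\begin{Lemma}[Long returns]\label{lem:long}
Let $\rho_0$ be small enough, $N>8n/\kappa$, $N'\in[N,2N]$, $r\in(0,\rho_0]$, and let $U$ be balanced. For $l=1,\dots,n$, let $P_l$ be a loop of type $l$, of period at most $N'$, with $\av{L+U}{P_l}\le r^2$. Let $X$ be the union of these loops.

Let $y$ be a Mather orbit of $U$, $J$ an interval of length $N'+\kappa N$, and $G\subset J$ a measurable set with $|G|\ge(1-\alpha)|J|$. Assume that, for some $k$ and all $t\in G$,
$$
\phi_k(y(t))\ge1-\alpha,\qquad d_X(y(t))\le r,\qquad\Delta(y(t))\ge K^2r .
$$
Then there are $t,t'\in G$ with $t'-t>R$ and $|y(t')-y(t)|\le(K+2)r$.
\end{Lemma}

\begin{proof}
Suppose not. Cut each $P_l$ into consecutive arcs of length $Kr$, called full, and at most one shorter arc. For an arc $I$, let $\tau_I$ be its duration and $G_I=\{t\in G:\ d_I(y(t))\le r\}$. These sets cover $G$, and we keep only the arcs for which $G_I\ne\emptyset$. Pick $t_I\in G_I$ and set $v_I=|\dot y(t_I)|$.

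If $t<t'$ belong to $G_I$, then $|y(t')-y(t)|\le(K+2)r<K^2r$. Our supposition gives $t'-t\le R$, and the bound on $\Delta$ then gives $t'-t<t_0$. Since $\dot y=Y(y)$, Gronwall's lemma yields $|\dot y(t)-\dot y(t_I)|\le\alpha v_I$ for $|t-t_I|\le t_0$. It follows that
$$
|G_I|\le\min\Big(1,\frac{(K+2)r}{(1-\alpha)v_I}\Big),\qquad v_I\ge|y(t_I+t_0)-y(t_I)|\ge K^2r .
$$

Let $I$ be a full arc. It lies within $(K+1)r$ of $y(t_I)$. By Lemma \ref{lem:basic}(i),
$$
Kr\le\tau_I\big(v_I+C_0(K+1)r\big)+C_0\int_Ie^{1/2},
$$
where $e$ is the excess of the loop containing $I$. Dividing by $v_I$, we get
$$
\frac{Kr}{v_I}\le\Big(1+\frac{2C_0}{K}\Big)\tau_I+\frac{C_0}{K^2r}\int_Ie^{1/2}.
$$
By the Cauchy--Schwarz inequality, $\sum_I\int_Ie^{1/2}\le nN'r$. For $\rho_0$ small we have $\phi_k\ge1-2\alpha$ on each $I$, so that
$$
(1-2\alpha)\sum_I\tau_I\le N'\sum_l\av{\phi_k}{P_l}\le(1+n\alpha)N'.
$$
Summing over the arcs and using \eqref{constK}, we obtain $|G|\le n+(1+\kappa/8)N'$. But $|G|\ge(1-\alpha)(1+\kappa/2)N'\ge(1+\kappa/4)N'$, a contradiction.
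\end{proof}

\begin{proof}[Proof of Theorem \ref{th:closing}]
We prove $(*)$. Fix $\rho_0$ small. Then fix $N$ so large that the two lemmas above apply, $2\kappa N\ge R+1$, and $\beta_k(0,N)\le\frac12\delta\ep\rho_0^2$ for all $k$. Set
$$
N_i=(1+3i\kappa)N,
$$
so that $N_i\le2N$ for $i\le n$.

The construction proceeds in rounds $i=0,1,\dots$, of which there will be at most $n+1$. Round $i$ starts from a balanced potential $U_i$ and a radius $\rho_i$ such that
\be\label{start}
\beta_k(U_i,N_i)\le\tfrac12\delta\ep\rho_i^2\qquad(k=1,\dots,n).
\ee
We begin with $U_0=0$. Each round adds $\ep$ times a sum of steps as in \eqref{steps}, and two terms of the form $b\cdot\phi$ with $|b|\le\ep\rho_0^2$. So, for $\rho_0$ small, all the potentials built in rounds $0,\dots,n$ have $\CC$ norm at most $(n+2)C_1\ep$, and \eqref{balance} applies to them.

\medskip
\noindent{\it Step 1: description of a round.} By \eqref{type}, the map $a\mapsto\big(a_k-\beta_k(U_i+a\cdot\phi,N_i)\big)_k$ is $2\alpha$-Lipschitz on $\R^n$. Let $a$ be its fixed point and $W_0=U_i+a\cdot\phi$. Then $\beta_k(W_0,N_i)=0$ for all $k$. Since $\beta_k(U_i,N_i)\ge\lambda(U_i)=0$, inequality \eqref{start} gives $|a|\le\delta\ep\rho_i^2$. Let $P_k$ be a loop which realizes $\beta_k(W_0,N_i)$, and let $X_i$ be the union of $P_1,\dots,P_n$. Define
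$$
s_j=2^{-j}\rho_i,\qquad W_{j+1}=W_j+\ep S_{X_i,s_j},\qquad g_j=-\lambda(W_j).
$$
The steps are nonnegative and vanish on $X_i$. Hence
\be\label{level}
\beta_k(W_j,N_i)=\av{L+W_j}{P_k}=0\qquad\forall j,k,
\ee
and the sequence $g_j$ is nonnegative and nonincreasing. Also $g_0\le|a|\le\delta\ep s_0^2$. We say that the round {\it succeeds} if $g_j\le\delta\ep s_j^2$ for all $j$.

Assume that it fails. Let $j+1$ be the first index at which the inequality is false, and put $r_i=s_j$. Then
$$
\tfrac14\delta\ep r_i^2<g_{j+1}\le g_j\le\delta\ep r_i^2 .
$$
By \eqref{balance} there is $b$ such that $U_{i+1}=W_{j+1}+b\cdot\phi$ is balanced. Since $\lambda(U_{i+1})=0$, we have $|b|\ge g_{j+1}$. Testing with $P_k$ gives $b_k\ge-2\alpha|b|$ for all $k$. So $|b|=b_{k_i}$ for some index $k_i$, which we call the {\it cause} of the failure. Testing with the Mather measure $\nu_{k_i}$ of $U_{i+1}$ gives $0\ge-g_{j+1}+(1-4\delta)|b|$. Thus
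\be\label{sizeb}
\tfrac14\delta\ep r_i^2<|b|\le2\delta\ep r_i^2 .
\ee

We claim that every balanced $U$ with
\be\label{near}
\|U-U_{i+1}\|_\infty\le\tfrac1{16}\delta\ep r_i^2
\ee
has the following properties:
\begin{itemize}
\item[(a$_i$)] $\beta_{k_i}(U,N_i)>\eta r_i^2$;
\item[(b$_i$)] the loops $P_k$ of $X_i$ satisfy $\av{L+U}{P_k}\le r_i^2$;
\item[(c$_i$)] $\nu(d_{X_i}>r_i)\le4\delta$ for every $\nu\in\M(U)$.
\end{itemize}
Indeed \eqref{type}, \eqref{level} and \eqref{sizeb} give $\beta_{k_i}(U_{i+1},N_i)\ge(1-2\alpha)|b|\ge\delta\ep r_i^2/8$, whence (a$_i$). Property (b$_i$) follows from \eqref{level} and \eqref{sizeb}. Finally, if $\tilde\nu$ is the lift of $\nu$,
$$
0=\int(L+U)\,d\tilde\nu\ge-g_j+\ep r_i^2\,\nu(d_{X_i}>r_i)-|b|-\tfrac1{16}\delta\ep r_i^2,
$$
which gives (c$_i$).

We set $\rho_{i+1}^2=\delta r_i^2/64$. By construction $\|U_{i+1}-U_i\|_\infty\le(3\delta+\frac43)\ep\rho_i^2\le2\ep\rho_i^2$. Summing over the rounds, we see that $\|U_{i+1}\|_\infty\le4\rho_0^2$. We also see that every later potential $U_{i'+1}$, $i'\ge i$, lies within $4\ep\rho_{i+1}^2$ of $U_{i+1}$, and so satisfies \eqref{near}.

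\medskip
\noindent{\it Step 2: after a failure, the next round can start.} We need some notation. Let $U$ be balanced, and let $Z_0\subset\Gamma(U)$ be a Borel set which contains $\{\phi_k<1-\alpha/4\}$ and satisfies $\nu_k(Z_0)\le20\delta/\alpha$. Define $Z_{l+1}$ as the union of $Z_l$ and of the points whose orbit spends in $Z_l$ more than a fraction $\alpha/4$ of some interval $[0,T]$. The maximal ergodic inequality gives $\nu_k(Z_{l+1})\le(5/\alpha)\nu_k(Z_l)$. So $\nu_k(Z_3)\le1/4$, and there is a Mather orbit $y$ with $y(0)\notin Z_3$.

Along any arc which starts outside $Z_1$, the average of $\phi_k$ is at least $1-\alpha/2$. For $\rho_0$ small and $r\le\rho_0$, Lemma \ref{lem:basic}(ii) and the choice of $R$ then give the following.
\begin{quote}
$(\dagger)$ Take one or two arcs which start outside $Z_1$, each of duration at least $1$ and of total duration $\tau\ge R$. If they close up with gaps at most $(K+2)r$, then $\beta_k(U,\tau)\le\eta r^2$.
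\end{quote}

Now assume that round $i$ has failed, and let $U=U_{i+1}$. Since $\eta r_i^2=\frac12\delta\ep\rho_{i+1}^2$, we must prove that $\beta_k(U,N_{i+1})\le\eta r_i^2$ for every $k$. By Lemma \ref{lem:short} we may assume that $\nu_k(\Delta<K^2r_i)\le4\delta$. Take
\be\label{Z0}
Z_0=\{\phi_k<1-\alpha/4\}\cup\{\Delta<K^2r_i\}\cup\{d_{X_i}>r_i\}.
\ee
By Markov's inequality and (c$_i$), $\nu_k(Z_0)\le8\delta/\alpha+8\delta$. Thanks to (b$_i$), Lemma \ref{lem:long} applies with $X_i$, $r_i$, $J=[0,N_i+\kappa N]$ and $G=\{t\in J:\ y(t)\notin Z_2\}$. The return which it provides and $(\dagger)$ give $\beta_k(U,N_i+\kappa N)\le\eta r_i^2$, as required.

\medskip
\noindent{\it Step 3: no index is the cause of two failures.} Suppose that $k_i=k_{i'}=k$ with $i<i'\le n$. Let $U=U_{i'+1}$. Properties (a), (b), (c) hold for $U$ with both indices $i$ and $i'$, and $r_{i'}<r_i$. By (a$_i$) and Lemma \ref{lem:short}, $\nu_k(\Delta<K^2r_i)\le4\delta$. Let $Z_0$ be the union of the set \eqref{Z0} and of $\{d_{X_{i'}}>r_{i'}\}$. Its measure is at most $20\delta/\alpha$, so we can define $Z_1,Z_2,Z_3$ and $y$ as in Step 2.

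Apply Lemma \ref{lem:long} with $X_{i'}$, $r_{i'}$ and $J=[0,N_{i'}+\kappa N]$. We find times $t<t'$, at which $y$ is outside $Z_2$, with
$$
R<t'-t\le N_{i'}+\kappa N,\qquad|y(t')-y(t)|\le(K+2)r_{i'} .
$$
By $(\dagger)$ and (a$_{i'}$), we must have $t'-t>N_{i'}$.

Since $y(t)\notin Z_2$, the orbit spends in $Z_1$ at most a fraction $\alpha$ of the interval $[t+1,\,t+1+N_i+\kappa N]$. Apply Lemma \ref{lem:long} to this interval, now with $X_i$ and $r_i$. We find in it times $t_1<t_2$, at which $y$ is outside $Z_1$, with
$$
t_2-t_1>R,\qquad|y(t_2)-y(t_1)|\le(K+2)r_i .
$$
By $(\dagger)$ and (a$_i$), we must have $t_2-t_1>N_i$.

Consider the two remaining arcs, $y|_{[t,t_1]}$ and $y|_{[t_2,t']}$. The first lasts at least $1$. The second lasts at least
$$
N_{i'}-1-N_i-\kappa N\ge2\kappa N-1\ge R .
$$
Their total duration is at most $N_{i'}+\kappa N-N_i\le(3n+1)\kappa N\le N_i$. Both start outside $Z_1$, and they close up with gaps at most $(K+2)r_i$. So $(\dagger)$ gives $\beta_k(U,N_i)\le\eta r_i^2$, which contradicts (a$_i$).

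\medskip
\noindent{\it Step 4: conclusion.} By Steps 2 and 3, one of the rounds $0,\dots,n$ succeeds. We keep the notation of Step 1 for this round and write $X=X_i$. The uniform limit $W_\infty$ of the $W_j$ satisfies $\lambda(W_\infty)=0$. By \eqref{steps},
\be\label{tail}
\lambda\big(W_j+6\ep\min(d_X^2,s_j^2)\big)\ge0\qquad\forall j .
\ee

Let us check that $X$ is smooth. Let $\gamma$ be any loop contained in $X$ with $\av{L+W_0}{\gamma}=0$. By \eqref{tail} with $j=0$, we have $\av{L+W_0}{\gamma+s\xi}\ge-Cs^2$ for every smooth periodic $\xi$. So the first variation vanishes, and $\gamma$ is a $\CC$ solution of the Euler--Lagrange equation of $L+W_0$. Linear changes of time cannot decrease its action, so its energy is zero.

This applies to each $P_k$. It also applies to the concatenation of $P_k$ and $P_l$ at any common point, including the case $k=l$. Hence the velocities agree at such a point, and the two solutions coincide up to a time shift. If the velocity of $P_k$ vanishes at a point $x$, the energy relation gives $L(x,0)+W_0(x)=0$. The constant loop at $x$ is then a solution, and $P_k$ is constant. So $X$ is a finite disjoint union of points and embedded closed $\CC$ curves.

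For $j$ large we can therefore use \eqref{well} and set $V'=W_j+7\ep B_{X,s_j}$. Then $\|V'\|_{\CC}\le(n+9)C_1\ep$ and $\av{L+V'}{P_k}=0$ for all $k$. By \eqref{tail}, $\lambda(V'-c\,d_X^2)\ge0$ for some $c>0$. Hence $\lambda(V')=0$, $\Gamma(V')=X$, and $V'$ is locked.

The time average along $P_k$ belongs to $\M(V')$ and gives $\phi_k$ an integral at least $1-\alpha$. Let $\ep\to0$ with $\alpha$ and $\phi$ fixed. The limit points of these averages lie in $\M(0)$, and so have the form $\sum_l\theta_l\mu_l$ with $\theta_k\ge1-\alpha-\delta$. As $\alpha$ is arbitrarily small, $(*)$ follows.
\end{proof}

\section{Convergence}

Under our assumptions, \eqref{MFG} has a unique solution, with $u^T$ a Lipschitz viscosity solution and $m^T$ a bounded distributional solution \cite{LL,Ca}. We now show that the orbits of Theorem \ref{th:main} attract the players.

\begin{Theorem}\label{th:turnpike}
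Assume \eqref{hypH}, \eqref{hypF} and \eqref{hypM}. Let $V\in{\mathcal G}$, and let $\Gamma=\Gamma(\bar V)$ be the corresponding finite union of hyperbolic closed orbits. There is a constant $C$, independent of $T\ge1$ and of $m_0$, such that
$$
\int_0^T\!\!\int_{\T^d}d_\Gamma(x)^2\,m^T(t,x)\,dx\,dt\le C .
$$
For $V$ in the residual set of Theorem \ref{th:main}, $\frac1T\int_0^Tm^T(t)\,dt\to\bar m$ as $T\to\infty$.
\end{Theorem}

In particular, the mean time which a player spends at distance more than $r$ from $\Gamma$ is at most $C/r^2$, however long the game.

\begin{proof}
We follow the energy estimate of \cite{LL,Ca}, but keep the term which measures the lack of minimality. Let $\bar m\in{\mathcal S}(V)$, $v=-D_pH(x,Du^T)$, $f(t)=F(\cdot,m^T(t))-F(\cdot,\bar m)$ and
$$
A^T=\int_0^T\!\!\int\big(L(x,v)+\bar V-\bar\lambda\big)\,dm^T(t)\,dt .
$$
As $m^T$ is bounded, \eqref{MFG}-(ii) can be tested with Lipschitz functions. Testing with $u^T$ gives
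$$
\int u^T(0)\,dm_0\ge\bar\lambda T+A^T+\int_0^T\!\!\int f\,dm^T(t)\,dt-\|u^f\|_\infty .
$$
The function $u^T$ is a value function. Using the Mather orbits of $\bar V$ as competitors, we get
$$
\int u^T(0)\,d\bar m\le\bar\lambda T+\int_0^T\!\!\int f\,d\bar m\,dt+\|u^f\|_\infty .
$$
Any two points can be joined in unit time at bounded cost, so $|u^T(0,\cdot)-\min u^T(1,\cdot)|\le C$. Subtracting the two inequalities, we obtain
\be\label{energy}
A^T+\int_0^T\!\!\int f\,d(m^T(t)-\bar m)\,dt\le C .
\ee

Since $\bar V$ is locked, $\lambda(\bar V-cB_\Gamma)=\bar\lambda$ for some $c>0$. Let $w$ solve \eqref{cell} for this potential. Then $L(x,v)+\bar V-\bar\lambda\ge cB_\Gamma-Dw\cdot v$ a.e. Testing \eqref{MFG}-(ii) with $w$ yields
$$
A^T\ge c\int_0^T\!\!\int B_\Gamma\,dm^T(t)\,dt-2\|w\|_\infty .
$$
The second term of \eqref{energy} is nonnegative and $B_\Gamma\ge c'd_\Gamma^2$. This proves the estimate.

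Let $m_*$ be a limit point of $\frac1T\int_0^Tm^T(t)\,dt$. The time averaged laws of $(x,v)$ have bounded action, and their limit points are closed. As $A^T\le C$, we get $m_*\in\M(\bar V)$. By \eqref{energy} and \eqref{hypM}, $\int_0^T\|f(t)\|_2^2\,dt\le C$. The functions $f(t)$ are uniformly Lipschitz, so $\frac1T\int_0^T\|f(t)\|_\infty dt\to0$. Averaging in time the monotonicity inequality between $m^T(t)$ and a fixed measure $m'$, we find
$$
\int(F(\cdot,m')-F(\cdot,\bar m))\,d(m'-m_*)\ge0 .
$$
Take $m'=m_*+s(\bar m-m_*)$, divide by $s$ and let $s\to0$. With \eqref{hypM} this gives $F(\cdot,m_*)=F(\cdot,\bar m)$. So $m_*\in{\mathcal S}(V)$, and $m_*=\bar m$ when this set is a singleton.
\end{proof}

\section{Appendix: proof of Lemma \ref{lem:locked}}

The arguments are of a classical kind; compare \cite{CI} for hyperbolicity and \cite{Be} for semicontinuity. Let $V$ be locked, with Mather set $\Gamma$ made of $n$ orbits. We may assume $\lambda(V)=0$, so that
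\be\label{coercive}
\av{L+V}{\gamma}\ge c\,\av{d_\Gamma^2}{\gamma}\qquad\mbox{for every loop }\gamma .
\ee

\noindent{\it Hyperbolicity.} If an equilibrium $z\in\Gamma$ is not hyperbolic, the linearized equation has a nonzero periodic or constant solution $\xi$. The loops $z+s\xi$ then have action $o(s^2)$, which contradicts \eqref{coercive}.

Let $\gamma$ be a periodic orbit in $\Gamma$, let $A$ be its linearized Poincar\'e map in the energy level, and let $p_0=D_vL(\gamma(0),\dot\gamma(0))$. If $A$ has an eigenvalue of modulus one, there is a real vector $w$ such that $|A^jw|$ is bounded above and away from zero. Take a ${\mathcal C}^1$ curve of initial data in the section, tangent to $w$. Let $y_s$ be the corresponding orbits up to their $j$-th return, with endpoints $x_s^-$ and $x_s^+$.

For fixed $j$ and small $s$, the endpoints in phase space have $s$-derivatives bounded independently of $j$. The energy is zero, so the first variation formula has no term coming from the duration. Hence the action of $y_s$ is $p_0\cdot(x_s^+-x_s^-)+O(s^2)$. One more turn along $\gamma$, deformed to go from $x_s^+$ to $x_s^-$, has action $p_0\cdot(x_s^--x_s^+)+O(s^2)$. By \eqref{coercive},
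$$
\limsup_{s\to0}\ s^{-2}\int d_\Gamma(y_s)^2\,dt\le C,
$$
with $C$ independent of $j$. But each of the $j$ turns contributes at least a fixed positive amount to the left-hand side. Indeed, a Jacobi field of the form $a(t)\dot\gamma(t)$ changes the energy by $\dot a\,D^2_{vv}L(\dot\gamma,\dot\gamma)$. So a Jacobi field tangent to the energy level has a nonzero normal component somewhere on each turn, unless it is a constant multiple of $\dot\gamma$. For large $j$ we reach a contradiction.

\medskip
\noindent{\it Semicontinuity of the Mather set.} Let $V_j\to V$ in $\CC$. We may assume that normalized solutions $u_j$ of \eqref{cell} for $V_j$ converge uniformly to a solution $u$ for $V$. Arcs of Mather orbits of $V_j$ with bounded duration then have total excess $o(1)$ with respect to $(V,u)$.

Suppose that there are points $x_j\in\Gamma(V_j)$ with $d_\Gamma(x_j)>2a>0$. We may take them recurrent. Fix $\rho<a$. Any arc can be closed at bounded cost, so by \eqref{coercive} there is $T_\rho$ such that, for large $j$, no Mather orbit of $V_j$ stays in $\{d_\Gamma\ge\rho\}$ for a time $T_\rho$. Follow the orbit of $x_j$ up to a time, larger than $1$, at which it is within $\rho$ of $x_j$. Each time this arc reaches the closed $\rho$-neighborhood of an orbit of $\Gamma$, skip to its last visit to that neighborhood. There remain at most $n+1$ arcs, each of duration at most $T_\rho$. Join them by arcs of the orbits of $\Gamma$ and by unit speed segments of length at most $\rho$.

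The resulting loop has bounded speed, passes through $x_j$, and has action at most $C\rho+o(1)$. By \eqref{coercive}, its action is at least a positive constant independent of $\rho$ and $j$. This is absurd for small $\rho$. Hence $\sup_{\Gamma(V_j)}d_\Gamma\to0$.

Limits of Mather orbits of $V_j$ thus lie in $\Gamma$ and have zero excess. By Lemma \ref{lem:basic}(i) they are Mather orbits of $V$, so the convergence also holds in phase space. By hyperbolicity, for all $V'$ in an open neighborhood of $V$, the set $\Gamma(V')$ consists of continuations of some of the orbits of $\Gamma$.

\medskip
\noindent{\it Openness.} Let $V'$ belong to this neighborhood. Set $\Gamma'=\Gamma(V')$, $V'_s=V'-sB_{\Gamma'}$ and $\ell_s=\lambda(V')-\lambda(V'_s)\ge0$. The orbits of $\Gamma'$ are still orbits for $V'_s$, with the same energy. Since $\M$ has a closed graph, for small $s>0$ the set $\Gamma(V'_s)$ consists of continuations of some of them to an energy shifted by $\ell_s$. So it lies within $C\ell_s$ of $\Gamma'$. For $m_s\in\M(V'_s)$ we obtain
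$$
\ell_s\le s\int B_{\Gamma'}\,dm_s\le Cs\,\ell_s^2 .
$$
Hence $\ell_s=0$ for small $s$, and $V'$ is locked. \qed

\end{document}
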